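# Super-Brownian scaling limit of critical loop-soup clusters in dimensions six and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge6$, we prove that large clusters of the critical Brownian loop soup on the cable graph of $\mathbb Z^d$ converge to super-Brownian motion, jointly as measures and as compact sets. For $d\ge7$ this proves a conjecture of Werner. In the upper critical dimension $d=6$ the normalization has logarithmic corrections, which we determine with their exact constants. Sharp one-arm and volume asymptotics follow.

## 1. Introduction

Let $\widetilde{\mathbb Z}^d\subset\mathbb R^d$ be the union of the unit edges of $\mathbb Z^d$, and let $G$ be the Green function of the Dirichlet form $\int|u'|^2$ on it. On vertices, $G=(-\Delta_{\mathbb Z})^{-1}$, where $\Delta_{\mathbb Z}u(x)=\sum_{y\sim x}(u(y)-u(x))$. Let $\phi$ be the continuous centred Gaussian field with covariance $G$.

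A *cluster* is a connected component of $\{\phi\neq0\}$. By Lupu's coupling [Lu], these are the clusters of the critical Brownian loop soup. We write $\mathcal C_x$ for the cluster of $x$, $\mathcal C=\mathcal C_0$, and $|\mathcal C|$ for its number of vertices. Put
$$g=G(0,0),\qquad \kappa=\sqrt{2/(\pi g)}.$$

### Previous results

Werner [W1] conjectured that the clusters have a scaling limit for $d=3,4,5$, and that for $d>6$ large clusters are described by integrated super-Brownian excursion (ISE). Cai and Ding [CD3] recently proved the first conjecture. For $d\ge6$, the best results known to us on the size of clusters are estimates up to constants.

* For $d\ge7$, the one-arm probability is of order $N^{-2}$ and $\mathbb P(|\mathcal C|\ge n)$ is of order $n^{-1/2}$ (Cai–Ding [CD1]; see also [DPR2, RSZ]).
* For $d=6$, Cai and Ding [CD2] showed that the one-arm probability is $N^{-2+o(1)}$. Gao [Ga] proved that it is of order $N^{-2}\sqrt{\log N}$, a result also announced by Rodriguez, Shi and Zhang [RSZ]. Gao also showed that a box contains of order $\log N$ macroscopic clusters with volume of order $N^4/\sqrt{\log N}$, and he predicted an ISE limit in this dimension.

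Super-Brownian limits are known for high-dimensional Bernoulli percolation [BH, CCFK]. Superprocess limits are known for long-range percolation at its critical dimension [Hu].

### Results

Let $\mathbb N_x$ be the canonical measure, started at $x$, of super-Brownian motion with generator $\Delta$ and branching mechanism $u^2$. Write $\mathbb N=\mathbb N_0$. Let $\mathcal I$ be the total occupation measure and $\mathcal R=\operatorname{supp}\mathcal I$. We give finite measures the weak topology and nonempty compact sets the Hausdorff topology.

For $d\ge7$, let $s_N=s(d)\in(0,\infty)$ be the constant constructed in Section 4. For $d=6$, let
$$s_N=\sqrt{\frac{\log N}{32\pi^3}}.$$
In both cases set
$$p_N=\frac{2\kappa s_N}{N^2},\qquad m_N=\frac{\kappa N^4}{2s_N},\qquad \mathcal I_N=\frac1{m_N}\sum_{x\in\mathcal C\cap\mathbb Z^d}\delta_{x/N},\qquad \mathcal R_N=\frac1N\,\overline{\mathcal C}.$$

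**Theorem 1.** *Let $d\ge6$. For every bounded continuous $F$ that vanishes on a neighbourhood of $(0,\{0\})$,*
$$p_N^{-1}\,\mathbb E\,F(\mathcal I_N,\mathcal R_N)\longrightarrow\mathbb N[F(\mathcal I,\mathcal R)].$$

**Corollary 2.** *Let $d\ge6$.*

*(i) Let $D\ni0$ be bounded, open and convex, and let $U_D$ be the maximal solution of $\Delta U=U^2$ in $D$. Then $\mathbb P(\mathcal C\not\subset ND)\sim U_D(0)p_N$. For $d=6$ this reads*
$$\mathbb P(\mathcal C\not\subset ND)\sim\frac{U_D(0)}{2\pi^2\sqrt g}\,\frac{\sqrt{\log N}}{N^2}.$$

*(ii) As $n\to\infty$,*
$$\mathbb P(|\mathcal C|\ge n)\sim\begin{cases}(2\kappa^3s(d)/\pi)^{1/2}\,n^{-1/2},&d\ge7,\\[2pt] \kappa^{3/2}(32\pi^5)^{-1/4}\,n^{-1/2}(\log n)^{1/4},&d=6.\end{cases}$$

*(iii) Condition on $|\mathcal C|\ge n$. Dilate the uniform probability measure on the vertices of $\mathcal C$ by $|\mathcal C|^{-1/4}$ if $d\ge7$, and by $|\mathcal C|^{-1/4}(\log n)^{-1/8}$ if $d=6$. It then converges in law to a fixed dilation of ISE.*

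*(iv) Define $(\mathcal I_N^{\mathcal K},\mathcal R_N^{\mathcal K})$ in the same way for every cluster $\mathcal K$. Let $F$ be bounded and continuous, and zero unless the mass exceeds a fixed $\varepsilon>0$ and the set lies in a fixed ball. Then*
$$\frac1{4s_N^2N^{d-6}}\,\mathbb E\sum_{\mathcal K}F(\mathcal I_N^{\mathcal K},\mathcal R_N^{\mathcal K})\longrightarrow\int_{\mathbb R^d}\mathbb N_x\Big[\frac{F(\mathcal I,\mathcal R)}{\mathcal I(1)}\Big]dx.$$

The proofs do not use the earlier one-arm or volume estimates.

### Method

We start from the idea behind the intensity doubling theorem of Lupu and Werner [LW]. Werner's switching property [W2] replaces a connection made of many small loops by one Brownian path, which can then be studied with Green function estimates. They apply this to the rare clusters that contain a large cycle. We apply the two-point form of switching to typical large clusters, for two purposes:

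1. to prove that the capacity of a cluster is asymptotically proportional to its mass (Sections 4 and 5);
2. to exclude long arms that carry no mass (Section 7).

The first statement turns an exact Cameron–Martin identity into the equation $-\Delta u+u^2=f$ of super-Brownian motion (Section 6).

Several ingredients have precedents. The Cameron–Martin identity is a version of the computations giving the law of the cluster capacity [DW, DPR1]. Section 5 adapts the variational and last-exit methods for the random walk range [JO, La], and the proof of Janson's inequality [J1]. Gao [Ga] used path insertion to bound the expected capacity in $d=6$ up to a constant. Section 7 uses a recursion of the type in [KN], and deduces convergence of sets from a lower mass bound, as in [CCFK].

## 2. Preliminaries

Throughout, $d\ge6$, $|\cdot|$ is the Euclidean norm, $\langle x\rangle=1+|x|$, and $B_r=\{x\in\mathbb Z^d:|x|\le r\}$. Sums over points run over vertices, and sums over clusters run over clusters containing a vertex. Constants may depend on $d$ and on fixed test functions. For a function $H$ on $\mathbb R^d$, let $H_N(x)=H(x/N)$ on vertices, extended linearly along edges. Put
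$$M_{\mathcal K}=\sum_{x\in\mathcal K}|\phi_x|\delta_x,\qquad\widehat{\mathbb E}Y=\mathbb E[|\phi_0|Y],\qquad\mathbb E^*Y=\mathbb E[(1+|\phi_0|)Y].$$

Let $\Gamma$ be the Green function of $-\Delta$ on $\mathbb R^d$. For $d=6$, $\Gamma(x)=|x|^{-4}/(4\pi^3)$. The lattice asymptotics [LL, Theorem 4.3.1] and linear interpolation give
$$G(u,v)\asymp\langle u-v\rangle^{2-d},\qquad G(u,v)=\Gamma(u-v)+O(|u-v|^{1-d})\quad(|u-v|\ge1).\tag{2.1}$$
We often use the bound $\sum_w\langle x-w\rangle^{-a}\langle w-y\rangle^{-b}\lesssim\langle x-y\rangle^{d-a-b}$, valid for $a,b<d<a+b$.

### The field

We use three standard facts [Lu].

**Signs.** Almost surely all clusters are bounded, no vertex is a zero of $\phi$, and no zero is isolated. Given $|\phi|$, the signs of the clusters are independent and uniform. Gaussian regression then gives, for $j\geq 0$,
$$\mathbb E[|\phi_x|^j|\phi_y|;x\leftrightarrow y]=c_jG(x,y),\qquad c_j=\mathbb E|\phi_0|^{j+1}/g.\tag{2.2}$$
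In particular $c_0=\kappa$ and $c_1=1$.

**Monotonicity.** The field $\phi^2/2$ is the occupation field of a Poisson process of loops. Hence monotone functionals of $|\phi|$ satisfy the FKG inequality [LP, Theorem 20.4]. For increasing $Y\ge0$ this gives
$$\mathbb EY\lesssim\mathbb E[|\phi_x|Y],\qquad\mathbb E[Y;|\phi_x|\le\delta]\lesssim\delta\,\mathbb EY.\tag{2.3}$$
In particular $\mathbb P(x\leftrightarrow y)\lesssim G(x,y)$. By restriction of the loop soup, the absolute value of the field with zero boundary condition on a compact set is stochastically dominated by $|\phi|$.

**Markov property.** Call a set *admissible* if it is compact, connected and contains a vertex. Let $\Omega$ be the union of a fixed admissible set and the closures of all clusters meeting it. Given $\Omega$ and $\phi|_\Omega$, the field outside $\Omega$ is centred Gaussian, with covariance the Green function $G^\Omega$ killed on $\Omega$.

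### Potential theory

Let $X$ be Brownian motion on $\widetilde{\mathbb Z}^d$, independent of $\phi$, with laws $P_u$ and hitting times $\tau_A$. For admissible $A$, let $e_A$ be the equilibrium measure, and set
$$v_A(u)=P_u(\tau_A<\infty)=Ge_A(u),$$
$$J_A(y,z)=G(y,z)-G^A(y,z)=E_y[G(X_{\tau_A},z);\tau_A<\infty].$$
A cluster used as a subscript here stands for its closure.

A *tip* of a vertex $x$ is the first zero of $\phi$ along an edge issued from $x$. The measure $e_{\mathcal K}$ is carried by the tips of the vertices of $\mathcal K$, and distinct vertices have distinct tips.

Since $Ge_A\le1$, every unit ball has $e_A$-mass at most $C$. The probability that $X$ started at $u$ hits the unit ball about $x$ is at most $CG(u,x)$. Every point of $A$ is within distance 1 of a vertex of $A$. Therefore
$$v_A(u)\lesssim\sum_{x\in A}G(u,x),\qquad J_A(y,z)\lesssim\sum_{x\in A}G(y,x)G(x,z).\tag{2.4}$$

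**Lemma 3.** *The symmetric function $T(x,y,z)=\mathbb E[|\phi_x\phi_y\phi_z|;\,y,z\in\mathcal C_x]$ satisfies*
$$T(x,y,z)=\mathbb E[|\phi_x|J_{\mathcal C_x}(y,z)]+\kappa G(x,y)G(x,z)\lesssim\sum_wG(x,w)G(y,w)G(z,w).\tag{2.5}$$

*Proof.* The Markov property gives
$$\mathbb E[|\phi_x|\phi_y\phi_z]=T(x,y,z)+\mathbb E[|\phi_x|G^{\mathcal C_x}(y,z)].$$
By Gaussian integration by parts, the left side equals $G(y,z)\mathbb E|\phi_x|+\kappa G(x,y)G(x,z)$. This proves the identity. The bound follows from (2.2) and (2.4). ∎

By (2.3), the bound also holds with any of the three factors $|\phi|$ omitted. Summing it gives
$$\mathbb E^*\Big(\sum_{x\in\mathcal C}G(y,x)(1+|\phi_x|)\Big)^2\lesssim\sum_wG(0,w)\langle w-y\rangle^{8-2d}\lesssim\begin{cases}\langle y\rangle^{-2},&d=6,\\ \langle y\rangle^{3-d},&d\ge7.\end{cases}\tag{2.6}$$

Let $h$ be compactly supported and linear on edges. Put $\rho=-\Delta_{\mathbb Z}h$, so that $h=G\rho$, and define the weighted capacity
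$$\mathcal E_A(h)=\sum_{y,z}\rho(y)J_A(y,z)\rho(z).$$

**Lemma 4.** *With the supremum taken over finite signed measures on $A$,*
$$\mathcal E_A(h)=\sup_\nu\,\{2\nu(h)-\nu(G\nu)\}.\tag{2.7}$$
*Moreover,*
$$e_A(h^2)\le\mathcal E_A(h)\le e_A(h^2)+\int v_A^2|h'|^2.\tag{2.8}$$

*Proof.* The number $\mathcal E_A(h)$ is the variance of the projection of $\sum\rho(y)\phi_y$ onto the span of $\phi|_A$. This is (2.7).

For $\nu=he_A$, the inequality $2h(u)h(w)\le h(u)^2+h(w)^2$ gives $\nu(G\nu)\le e_A(h^2)$. The lower bound follows.

For the upper bound, note that $hv_A=h$ on $A$. Hence, for every $\nu$,
$$2\nu(h)=2\int(hv_A)'(G\nu)'\le\int|(hv_A)'|^2+\nu(G\nu).$$
Finally $|(hv_A)'|^2=v_A'\,(h^2v_A)'+v_A^2|h'|^2$, and the first term integrates to $e_A(h^2)$. ∎

### Super-Brownian motion

We use the following standard facts [LG]. The set $\mathcal R$ is compact and contains the starting point. For continuous compactly supported $f\ge0$, we have $\mathbb N_x[\mathcal I(f)]=\Gamma*f(x)$, and $u_f(x)=\mathbb N_x[1-e^{-\mathcal I(f)}]$ satisfies
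$$u_f+\Gamma*u_f^2=\Gamma*f.\tag{2.9}$$
With $D$ as in Corollary 2,
$$\mathbb N[1-e^{-\lambda\mathcal I(1)}]=\sqrt\lambda,\qquad\mathbb N(\mathcal I(1)>a)=(\pi a)^{-1/2},\qquad\mathbb N(\mathcal R\not\subset rD)=r^{-2}U_D(0).\tag{2.10}$$
Given $\mathcal I(1)$, the measure $\mathcal I/\mathcal I(1)$ dilated by $\mathcal I(1)^{-1/4}$ is a fixed dilation of ISE.

## 3. Switching

Let $\ell_u(t)$ be the local times of $X$, normalized by $E_x\ell_u(\infty)=G(x,u)$, and put
$$\psi^t=\sqrt{\phi^2+2\ell(t)}.$$
The clusters of $\psi^t$ are the components of $\{\psi^t>0\}$. For $t>0$, the set $\{\ell(t)>0\}$ is connected, contains $X_0$ and is dense in $X[0,t]$. So the $\psi^t$-cluster of $X_0$ is the union of this set and the $\phi$-clusters met by $X[0,t]$. When $X$ hits a tip of a cluster, it immediately enters that cluster.

Let $\zeta_r$ be the first time at which $X$ is at a vertex at distance more than $r$ from $X_0$.

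**Lemma 5 (switching).** *For vertices $x,y$ and measurable $F\ge0$,*
$$\mathbb E[|\phi_x\phi_y|F(|\phi|);x\leftrightarrow y]=\mathbb E\,E_x\int_0^\infty F(\psi^t)\,d\ell_y(t).\tag{3.1}$$

This is the switching identity of [W2], integrated over the values of the field at the endpoints. In this form it has a direct proof. By the independence of signs, the left side is $\mathbb E[\phi_x\phi_yF(|\phi|)]$, and (3.1) is then Dynkin's isomorphism [MR, Section 8.1].

We also need a version for connections to a set.

**Lemma 6.** *Let $D$ be a finite set of vertices and $a_D(x)=\mathbb E[|\phi_x|;x\leftrightarrow D]$. Let $\tau\le\tau_D$ be a stopping time of $X$ such that $X_\tau$ is a vertex when $\tau<\infty$. For bounded decreasing $F\ge0$,*
$$\widehat{\mathbb E}[F(|\phi|);0\leftrightarrow D]\le E_0\big[a_D(X_\tau)\,\mathbb EF(\psi^\tau);\ \tau<\infty\big].$$

*Proof.* For $z\in D$, let $\Sigma_z(\psi)$ be the sum of $\psi$ over the vertices of $D$ in the $\psi$-cluster of $z$. It is increasing in $\psi$, and
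$$\mathbf 1_{x\leftrightarrow D}=\sum_{z\in D}\frac{|\phi_z|\mathbf 1_{x\leftrightarrow z}}{\Sigma_z(|\phi|)}.$$
By (3.1), for any $\Phi\ge0$,
$$\mathbb E[|\phi_x|\Phi(|\phi|);x\leftrightarrow D]=\sum_{z\in D}\mathbb E\,E_x\int\frac{\Phi(\psi^t)}{\Sigma_z(\psi^t)}\,d\ell_z(t).\tag{3.2}$$
Take $x=0$ and $\Phi=F$. Only times $t\ge\tau$ contribute. Removing the local time $\ell(\tau)$ from the field in the denominator increases the right side.

Now use the strong Markov property at $\tau$, and read (3.2) from right to left with $x=X_\tau$ and $\Phi(\psi)=F(\sqrt{\psi^2+2\ell(\tau)})$. This gives the upper bound
$$E_0\big[\mathbb E[|\phi_{X_\tau}|F(\psi^\tau);X_\tau\leftrightarrow D];\ \tau<\infty\big].$$
Apply FKG to the inner expectation. ∎

The next two sections prove the main estimate.

**Proposition 7 (capacity is proportional to mass).** *Let $d\ge6$, $0\le H\in C_c^\infty(\mathbb R^d)$ and $h=H_N$. Then*
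$$\mathbb E\,\big|s_N\,\mathcal E_{\mathcal C}(h)-M_{\mathcal C}(h^2)\big|=o(N^2).$$

We may assume $H\not\equiv0$, so that $\mathbb EM_{\mathcal C}(h^2)\asymp N^2$.

## 4. Local observables, and Proposition 7 for $d\ge7$

**Lemma 8.** *Let $d\ge6$. Let $F$ be a bounded function of $|\phi|$ on a bounded region, and let $F_x$ be its translate by $x$. There is a constant $c_F$ such that, for every $f\in C_c^\infty(\mathbb R^d)$,*
$$\mathbb E\,\Big|\sum_{x\in\mathcal C}f_N(x)\big(F_x-c_F|\phi_x|\big)\Big|=o(N^2).$$
*For $F\equiv1$ one has $c_F=\kappa$.*

*Proof.* The field consists of its vertex values and of independent Brownian bridges on the edges. The variable $\xi_x=\operatorname{sgn}(\phi_x)F_x$ is an odd function of the field on finitely many edges near $x$. Its Wiener chaos expansion therefore has the form
$$\xi_x=\sum_z\alpha_z\phi_{x+z}+\beta_x+\xi'_x.$$
Here the sum is finite, $\beta_x$ is linear in finitely many bridges, and $\xi'_x$ has only components of order at least 3. Put $c_F=\sum_z\alpha_z$. For $F\equiv1$ the first chaos component is $\kappa\phi_x$.

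We claim that $\sum_xf_N(x)(\xi_x-c_F\phi_x)$ has variance $O(N^d)$. We treat its three parts separately.

* The part linear in the vertex values has coefficients $O(1/N)$ supported in $B_{CN}$. Its variance is $O(N^{-2}N^{d+2})$.
* The $\beta_x$ have finite range of dependence.
* The Gaussian spaces on which $\xi_x$ and $\xi_y$ depend have maximal correlation $\varrho\le C_F\langle x-y\rangle^{2-d}$. Their $n$-th chaoses have correlation at most $\varrho^n$ [J2]. Hence $\operatorname{Cov}(\xi'_x,\xi'_y)$ is absolutely summable in $y$.

This proves the claim.

Let $D_{\mathcal K}=\sum_{x\in\mathcal K}f_N(x)(F_x-c_F|\phi_x|)$. By the independence of signs, the claim says that $\mathbb E\sum_{\mathcal K}D_{\mathcal K}^2=O(N^d)$.

For $z\in B_{\varepsilon N}$, translation invariance, (2.2) and the Lipschitz property of $f$ give $\mathbb E|D_{\mathcal C}|\le\mathbb E|D_{\mathcal C_z}|+C_F\varepsilon N^2$. By Cauchy–Schwarz, the average of $\mathbb E|D_{\mathcal C_z}|$ over these $z$ is at most
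$$\frac1{|B_{\varepsilon N}|}\Big(\sum_{z,z'\in B_{\varepsilon N}}\mathbb P(z\leftrightarrow z')\Big)^{1/2}\Big(\mathbb E\sum_{\mathcal K}D_{\mathcal K}^2\Big)^{1/2}\le C_{F,\varepsilon}N.$$
Let $N\to\infty$ and then $\varepsilon\to0$. ∎

**Proof of Proposition 7 for $d\ge7$.** Let $Z_x$ be the set of tips of $x$. By (2.4) and (2.6), $\mathbb E\int v_{\mathcal C}^2|h'|^2=O(N)$. So (2.8) gives
$$\mathbb E\,\Big|\mathcal E_{\mathcal C}(h)-\sum_{x\in\mathcal C}h(x)^2e_{\mathcal C}(Z_x)\Big|=O(N).\tag{4.1}$$

We approximate $e_{\mathcal C}(Z_x)$ by a local observable. Let $\mathcal C_x^L$ be the component of $x$ in $\mathcal C_x\cap\{u:|u-x|\le L\}$, and put $F^L_x=e_{\mathcal C^L_x}(Z_x)$. Lemma 8 applies to $F^L$, with a constant $c_L$.

For $A\subset A'$ we have the sweeping identity $e_A=\int P_w(X_{\tau_A}\in\cdot\,)\,e_{A'}(dw)$. For $R\le L-1$ it gives
$$0\le F_x^L-e_{\mathcal C_x}(Z_x)\lesssim\sum_{y\in\mathcal C_x,\ |y-x|>R}G(x,y)+\sum_{|y-x|\le R}\mathbf 1\{y\in\mathcal C_x\setminus\mathcal C_x^L\}.\tag{4.2}$$
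Sum this over $x\in\mathcal C\cap B_{CN}$ and take expectations. By (2.5), the first term contributes at most a constant times
$$\sum_{x\in B_{CN}}\sum_{|y-x|>R}G(x,y)T(0,x,y)\lesssim N^2\sum_{|y|>R}\langle y\rangle^{2-d}\langle y\rangle^{4-d}\lesssim N^2R^{6-d}.\tag{4.3}$$

For the second term, take $L'>R$, $L\geq 2L'$ and $|x|\ge2L$, and apply (3.1) with a path from $x$ to $0$. Suppose that the $\phi$-cluster of $y$ stays within distance $L'$ of $x$. Suppose also that the path does not return within distance $L'$ of $x$ after time $\zeta_{L-1}$. If $y$ is in the $\psi^t$-cluster of $x$, the path must then meet the $\phi$-cluster of $y$ before $\zeta_{L-1}$. So $y$ is connected to $x$ within distance $L$ of $x$.

By the strong Markov property, the paths that do return have mass at most $C(L'/L)^{d-2}G(0,x)$ in (3.1). Hence
$$\mathbb E[|\phi_0\phi_x|;\,x\in\mathcal C,\ y\in\mathcal C_x\setminus\mathcal C_x^L]\lesssim G(0,x)\Big(\mathbb P(\operatorname{diam}\mathcal C\ge L'-R)+(L'/L)^{d-2}\Big).$$
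By (2.3), the unweighted probability is at most $\delta^{-2}$ times this expectation, plus $C\delta G(0,x)$.

Let $N$, $L$, $L'$, $1/\delta$ and $R$ tend to infinity in this order. With (4.1)–(4.3) and Lemma 8, we obtain
$$\lim_{L\to\infty}\limsup_{N\to\infty}N^{-2}\,\mathbb E|\mathcal E_{\mathcal C}(h)-c_LM_{\mathcal C}(h^2)|=0.$$
Since $\mathbb EM_{\mathcal C}(h^2)\asymp N^2$, the sequence $(c_L)$ is Cauchy. Its limit $c_\infty$ does not depend on $H$, and $\mathbb E|\mathcal E_{\mathcal C}(h)-c_\infty M_{\mathcal C}(h^2)|=o(N^2)$.

Finally, take $\nu=\eta hM_{\mathcal C}$ in (2.7). The computation (4.3), summed over all $y$, gives $\mathbb E\mathcal E_{\mathcal C}(h)\ge(c\eta-C\eta^2)N^2$. Thus $c_\infty>0$, and we set $s(d)=1/c_\infty$. ∎

## 5. Proposition 7 for $d=6$

Define a measure $q$ on the cable graph and functions $t,S$ by
$$q=\widehat{\mathbb E}\,e_{\mathcal C},\qquad t=\widehat{\mathbb E}\,v_{\mathcal C}=Gq,\qquad S(r)=\sum_{y\in B_r}G(0,y)t(y).$$
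We prove Proposition 7 with $S(N)$ in place of $s_N$. The result then yields a recursion that determines $S$.

By (2.2), $q$ gives mass at most $C\langle x\rangle^{-4}$ to the unit ball about $x$. Hence $t(y)\lesssim\langle y\rangle^{-2}$, and
$$0<S(0)\le S(r)\le S(R)\le S(r)+C\log(2R/r)\qquad(1\le r\le R).\tag{5.1}$$
We also have $S(r)=q(k_r)$, where $k_r(w)=\sum_{y\in B_r}G(w,y)G(0,y)$. This function satisfies
$$k_r(w)\asymp\langle w\rangle^{-2}\quad(|w|\le r),\qquad k_r(w)\lesssim r^2|w|^{-4}\quad(|w|>r).\tag{5.2}$$
Write $I_N=\widehat{\mathbb E}M_{\mathcal C}(h^2)$. By (2.2), $I_N\sim N^2\int H^2\Gamma$.

### 5.1. The lower bound

**Lemma 9.** *For large $N$, $\widehat{\mathbb E}\mathcal E_{\mathcal C}(h)\ge I_N/(S(N)+C)$. Moreover $S(N)\to\infty$.*

*Proof.* Let $x\ne0$ and $|y-x|\le|x|/2$. As in (2.4),
$$J_{\mathcal C_x}(y,0)\le G(x,0)v_{\mathcal C_x}(y)+C\sum_{w\in\mathcal C_x}G(y,w)\sup_{|u-w|\le1}\big(G(u,0)-G(x,0)\big)^+.$$
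By (2.1), the supremum is at most $C\langle w-x\rangle|x|^{-5}$ if $|w-x|\le3|x|/4$, and at most $C\langle w\rangle^{-4}$ otherwise. Multiply by $|\phi_x|$ and take expectations. The two ranges of $w$ contribute $O(|x|^{-5}\langle x-y\rangle^{-1})$ and $O(|x|^{-6})$ respectively. So (2.5) gives
$$T(0,x,y)\le G(0,x)\Big(t(y-x)+C|x|^{-1}\langle x-y\rangle^{-1}+\kappa G(x,y)\Big).$$
It follows that
$$\sum_{y:\,|y-x|\le|x|/2}G(x,y)T(0,x,y)\le G(0,x)\big(S(|x|)+C\big).$$

For all other pairs $(x,y)$ we have $G(x,y)\lesssim(1+|x|+|y|)^{-4}$. By (2.5), $\sum_{x,y\in B_R}T(0,x,y)\lesssim R^6$. Summing over dyadic $R$, these pairs contribute $O(N^2)$ to $\sum_{x,y\in B_{CN}}G(x,y)T(0,x,y)$.

Let $\nu=hM_{\mathcal C}$. Using $2h(x)h(y)\le h(x)^2+h(y)^2$ on $B_{CN}$, and then (5.1), we get
$$\widehat{\mathbb E}\,\nu(G\nu)\le(S(N)+C)I_N.$$
Inserting $\nu/(S(N)+C)$ in (2.7) proves the first assertion.

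Now take $H$ supported in $\{1\le|x|\le2\}$, and let $A_N=B_{3N}\setminus B_{N/2}$. For $y\in A_N$ we have $q(h^2)\lesssim N^4t(y)$. So (2.8) and $v_{\mathcal C}^2\le v_{\mathcal C}$ give
$$\widehat{\mathbb E}\mathcal E_{\mathcal C}(h)\lesssim N^{-2}\sum_{y\in A_N}t(y)\lesssim N^2\big(S(3N)-S(N/2)\big).$$
If $S$ were bounded, this would be $o(N^2)$, contradicting the first assertion. ∎

### 5.2. Concentration along the switched path

Define
$$f_r(y)=\mathbf 1_{|y|\le r}\min_{|u|\le1}G(u,y),\qquad U_r(x)=\sum_{y\in\mathcal C_x}f_r(y-x)|\phi_y|,$$
$$b(x)=\int\langle x-w\rangle^{-3}q(dw),\qquad V(r)=\sum_{x\in B_r}G(0,x)b(x)^2.$$

**Lemma 10.** *For $0<\varepsilon\le1/2$, $r\ge2$ and $|x|\ge4r$,*
$$\mathbb E^*\mathbf 1\{x\in\mathcal C,\ U_r(x)<(1-\varepsilon)S(r)\}\le C_\varepsilon\,G(0,x)\,\frac{1+V(r)}{S(r)^2}.$$

*Proof.* Write $S=S(r)$ and $f=f_r$. We may assume that $S$ is large in terms of $\varepsilon$, since otherwise the bound follows from (2.2).

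*Step 1: switching.* Let $0=\sigma_0<\sigma_1<\cdots$ be the successive times at which $X$ reaches a vertex different from the last one visited. Put $\omega=X[\sigma_1,\zeta_r]$. By (3.1), the left side equals
$$\mathbb E\,E_x\int\frac{1+1/\psi_0^a}{\psi_x^a}\,\mathbf 1\{U_r(x)[\psi^a]<(1-\varepsilon)S\}\,d\ell_0(a),$$
where $U_r(x)[\psi^a]$ is computed from the field $\psi^a$. Only times $a\ge\zeta_r$ contribute. For these,
$$U_r(x)[\psi^a]\ge\sum_{\mathcal K\cap\omega\ne\emptyset}M_{\mathcal K}(f(\cdot-x)),\qquad\psi^a_x\ge\ell_x(\sigma_1)^{1/2},\qquad\psi_0^a\ge\ell_0(a)^{1/2}.$$

We have $\int(1+\ell_0(a)^{-1/2})\,d\ell_0(a)=\ell_0(\infty)+2\ell_0(\infty)^{1/2}$. Given the path up to $\zeta_r$, its mean is at most $CG(X_{\zeta_r},0)\le CG(x,0)$. The variable $\ell_x(\sigma_1)$ is exponential and independent of $\omega$, so $\ell_x(\sigma_1)^{-1/2}$ contributes a finite factor.

After a translation, it remains to prove, for $X$ started at $0$, that
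$$\mathbb P\otimes P_0\big(U<(1-\varepsilon)S\big)\le C_\varepsilon\frac{1+V(r)}{S^2},\qquad\text{where } U=\sum_{\mathcal K\cap\omega\ne\emptyset}M_{\mathcal K}(f).\tag{5.3}$$

*Step 2: averaging over the field.* Let $\lambda=S^{-1/2}$. Define finite measures $\Pi\le\Pi_0$ on clusters by
$$\Pi=\mathbb E\sum_{\mathcal K}\frac{1-e^{-\lambda M_{\mathcal K}(f)}}\lambda\,\delta_{\mathcal K},\qquad\Pi_0=\mathbb E\sum_{\mathcal K}M_{\mathcal K}(f)\,\delta_{\mathcal K}=\sum_yf(y)\,\mathbb E[|\phi_y|\delta_{\mathcal C_y}].$$
Put $A(\omega)=\Pi\{\mathcal K:\mathcal K\cap\omega\ne\emptyset\}$.

For fixed $\omega$, the variable $U=\sum_yf(y)|\phi_y|\mathbf 1_{y\leftrightarrow\omega}$ is increasing in $|\phi|$. In the $y$-th term of $\mathbb E[Ue^{-\theta U}]$, condition on $\mathcal C_y$ and the field on it. The Markov property and stochastic domination give
$$-\frac d{d\theta}\mathbb Ee^{-\theta U}\ge\mathbb E\Big[\sum_{\mathcal K\cap\omega\ne\emptyset}M_{\mathcal K}(f)e^{-\theta M_{\mathcal K}(f)}\Big]\,\mathbb Ee^{-\theta U}.$$
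Integrating over $\theta\in[0,\lambda]$ gives $\mathbb Ee^{-\lambda U}\le e^{-\lambda A(\omega)}$. Hence the probability in (5.3) is at most
$$e^{-\varepsilon\sqrt S/2}+P_0\big(A(\omega)<(1-\varepsilon/2)S\big).\tag{5.4}$$

*Step 3: the mean.* By (2.1),
$$\int v_{\mathcal K}(0)\,d\Pi_0=\sum_yf(y)t(y)=S-O(1).$$
To pass from $\Pi_0$ to $\Pi$, fix $\omega'=X[0,\zeta_R]$. Let $\Omega$ be its union with the closures of the clusters it meets. The independence of signs, the Markov property and (2.4) give, in turn,
$$\mathbb E\sum_{\mathcal K\cap\omega'\ne\emptyset}M_{\mathcal K}(f)^2=\mathbb E\Big(\sum_{y\in\Omega}f(y)\phi_y\Big)^2=\mathbb E\sum_{y,z}f(y)J_\Omega(y,z)f(z)\lesssim\sum_wk_r(w)^2\,\mathbb P(w\leftrightarrow\omega').$$
Average over the path and let $R\to\infty$. By (2.3), $\mathbb Ev_{\mathcal C_w}(0)\lesssim t(w)$. So (5.2) gives
$$\mathbb E\sum_{\mathcal K}v_{\mathcal K}(0)M_{\mathcal K}(f)^2\lesssim\sum_wk_r(w)^2t(w)\lesssim S.$$
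Since $1-e^{-a}\ge a-a^2/2$ for $a\ge0$, we conclude that
$$\int v_{\mathcal K}(0)\,d\Pi\ge S-C\sqrt S.\tag{5.5}$$

*Step 4: averaging over the path.* Consider the bounded martingale
$$Y_j=\int v_{\mathcal K}(X_{\sigma_j\wedge\tau_{\mathcal K}})\,d\Pi.$$
If $X_{\sigma_j}=z$, then (2.1) and $v_{\mathcal K}=Ge_{\mathcal K}$ give
$$|Y_{j+1}-Y_j|\le\int\sup_{|u-z|\le1}|v_{\mathcal K}(u)-v_{\mathcal K}(z)|\,d\Pi_0\lesssim\sum_yf(y)\int\langle z-y-w\rangle^{-5}q(dw)\lesssim b(z).$$
Define $j_*$ by $\sigma_{j_*}=\zeta_r$. Summing the squared increments gives $E_0(Y_{j_*}-Y_0)^2\lesssim V(r)$.

A cluster that contains a vertex and meets $X[0,\sigma_1]$ contains a vertex of $B_1$. Therefore
$$Y_{j_*}-A(\omega)\le\sum_{z\in B_1}\Pi_0(z\in\mathcal K)+\int v_{\mathcal K}(X_{\zeta_r})\,d\Pi_0\lesssim1+\sum_{y\in B_r}\langle y\rangle^{-4}\langle X_{\zeta_r}-y\rangle^{-2}\lesssim1.$$
By (5.5), the event in (5.4) thus forces $Y_{j_*}-Y_0\le-\varepsilon S/4$. Chebyshev's inequality proves (5.3). ∎

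Let $Q(R)=q\{w:|w|\le R\}$.

**Lemma 11.** *We have $V(r)\lesssim S(r)$. If $Q(R)=o(R^2)$, then $V(r)=o(S(r))$.*

*Proof.* The pointwise bound on $q$ gives $b(x)\lesssim\langle x\rangle^{-1}$. By (5.2),
$$\sum_{x\in B_r}\langle x\rangle^{-5}b(x)\lesssim\int\min\big(\langle w\rangle^{-2},r\langle w\rangle^{-3}\big)\,q(dw)\lesssim S(r).\tag{5.6}$$
These two bounds give the first assertion.

Now suppose $Q(R)=o(R^2)$, and fix a small $\eta>0$. In the integral defining $b(x)$, the regions $|w-x|\le\eta|x|$ and $|w|\ge|x|/\eta$ contribute $O(\eta/|x|)$ for large $|x|$. The rest contributes at most $(\eta|x|)^{-3}Q(|x|/\eta)=o(1/|x|)$. Hence $b(x)=o(1/|x|)$. The second assertion follows from (5.6) and $S(r)\to\infty$. ∎

### 5.3. The upper bound

Fix $\varepsilon\in(0,1/2]$, and put $S=S(N)$ and $r=N/S$. By (5.1) and Lemma 9, we have $r\to\infty$ and $S(r)\sim S$.

Call a vertex $x\in\mathcal C$ *good* if $U_r(x)\ge(1-\varepsilon)S(r)$, and *bad* otherwise. By Lemma 10,
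$$\mathbb E^*\mathbf 1\{x\in\mathcal C\text{ is bad}\}\lesssim G(0,x)\big(\mathbf 1_{|x|<4r}+\eta_N\big),\qquad\eta_N=C_\varepsilon\frac{1+V(r)}{S^2}.\tag{5.7}$$
Split $e_{\mathcal C}=e^{\rm good}+e^{\rm bad}$ according to the vertex to which each tip belongs.

Let $\bar h(y)=\max_{|w-y|\le r+1}h(w)^2$. Then $\bar h\le h^2+CS^{-1}\mathbf 1_{B_{CN}}$. Since $Ge_{\mathcal C}=1$ on $\mathcal C$,
$$M_{\mathcal C}(\bar h)=\int\sum_{y\in\mathcal C}G(w,y)\bar h(y)|\phi_y|\;e_{\mathcal C}(dw)\ge(1-\varepsilon)S(r)\,e^{\rm good}(h^2).\tag{5.8}$$
By (5.7),
$$\mathbb E^*e^{\rm bad}(h^2)\lesssim N^2(S^{-2}+\eta_N).\tag{5.9}$$

We use these estimates twice. The first part of Lemma 11 gives $\eta_N=O(1/S)$. Taking $\varepsilon=1/2$ and $H\ge1$ on the ball of radius 2, we obtain from (5.8) and (5.9) that
$$Q(N)\lesssim N^2/S(N).\tag{5.10}$$
In particular $Q(N)=o(N^2)$. The second part of Lemma 11 now gives $\eta_N=o(1/S)$ for every fixed $\varepsilon$.

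It remains to bound the gradient term in (2.8). The function
$$\frac{GM_{\mathcal C}}{(1-\varepsilon)S(r)}+C\sum_{x\text{ bad}}G(\cdot,x)$$
is nonnegative, superharmonic and at least 1 on $\overline{\mathcal C}$. It therefore dominates $v_{\mathcal C}$. Since also $v_{\mathcal C}\le1$,
$$v_{\mathcal C}^2\lesssim S^{-2}(GM_{\mathcal C})^2+\sum_{x\text{ bad}}G(\cdot,x).$$
By (2.6) and (5.7),
$$\mathbb E^*\int v_{\mathcal C}^2|h'|^2\lesssim N^2S^{-2}+r^2+\eta_NN^2=o(N^2/S).\tag{5.11}$$

Put $D_N=S\,\mathcal E_{\mathcal C}(h)-M_{\mathcal C}(h^2)$. Combining (2.8), (5.8), (5.9) and (5.11), and letting $\varepsilon\to0$, we get $\mathbb E^*D_N^+=o(N^2)$. Lemma 9 gives $\widehat{\mathbb E}D_N\ge-o(N^2)$. Hence $\widehat{\mathbb E}|D_N|=o(N^2)$.

Finally $D_N^-\le M_{\mathcal C}(h^2)$, so (2.3) gives $\mathbb ED_N^-\le\delta^{-1}\widehat{\mathbb E}D_N^-+C\delta N^2$ for every $\delta>0$. We have proved
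$$\mathbb E^*\big|S(N)\,\mathcal E_{\mathcal C}(h)-M_{\mathcal C}(h^2)\big|=o(N^2).\tag{5.12}$$

### 5.4. The asymptotics of $S$

Let $q_N$ be the image of $S(N)N^{-2}q$ under $w\mapsto w/N$. By (2.8), (5.11) and (5.12), $q_N(H^2)\to\int H^2\Gamma$ for all $0\le H\in C_c^\infty$. So $q_N\to\Gamma(x)\,dx$ vaguely. By (5.10) and the monotonicity of $S$, we also have $q_N\{|w|\le R\}\lesssim R^2$ for all $R\ge1$.

Riemann summation gives $N^2(k_{2N}-k_N)(w)=k(w/N)+o(1)$ uniformly in $w$, where
$$k(w)=\int_{1<|y|\le2}\Gamma(w-y)\Gamma(y)\,dy.$$
Moreover $N^2(k_{2N}-k_N)(w)\lesssim\langle w/N\rangle^{-4}$. The bound on $q_N$ therefore makes the tails uniformly small, and
$$S(N)\big(S(2N)-S(N)\big)\longrightarrow\int k\,\Gamma=\int_{1<|y|\le2}\Gamma(y)\,(\Gamma*\Gamma)(y)\,dy.$$

In $\mathbb R^6$ we have $-\Delta|y|^{-2}=4|y|^{-4}$, so $\Gamma*\Gamma(y)=|y|^{-2}/(16\pi^3)$. The unit sphere has area $\pi^3$. The limit is thus $\log2/(64\pi^3)$. Since $S(2N)\sim S(N)$,
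$$S(2N)^2-S(N)^2\longrightarrow\frac{\log2}{32\pi^3}.$$
Summing over powers of 2 and using monotonicity gives $S(N)\sim s_N$. With (5.12), this proves Proposition 7 for $d=6$. ∎

## 6. The super-Brownian equation

From now on $d\ge6$ is arbitrary.

**Lemma 12.** *Let $h\ge0$ be compactly supported and linear on edges. Put $\rho=-\Delta_{\mathbb Z}h$,*
$$W=M_{\mathcal C}(\rho)+\tfrac12\mathcal E_{\mathcal C}(h),\qquad Z=M_{\mathcal C}(\rho^-).$$
*Then, for every $K>0$,*
$$\mathbb E[1-e^{-W}]=\mathbb P(|\phi_0|<h(0)),\qquad\mathbb E[e^{-W};Z>K]\le\mathbb P(Z>K).$$

*Proof.* With respect to the law of $\phi$, the law of $\phi-h$ has density
$$\exp\Big(-\sum_y\rho(y)\phi_y-\tfrac12\sum_{y,z}\rho(y)G(y,z)\rho(z)\Big).$$
By the Markov property, on $\{\phi_0>0\}$ its conditional expectation given $\mathcal C$ and $\phi|_{\mathcal C}$ is $e^{-W}$. So for every functional $F\ge0$ of the cluster of $0$ and of the absolute value of the field on it,
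$$\mathbb E[F(\phi)e^{-W}]=2\,\mathbb E[F(\phi-h);\ \phi_0>h(0)].$$
Taking $F=1$ gives the identity.

On $\{\phi_0>h(0)\}$, the cluster of $0$ for $\phi-h$ is contained in that for $\phi$, and it carries smaller values. Taking $F=\mathbf 1_{Z>K}$ therefore gives the inequality. ∎

Let $\mathcal M_N=2s_NN^{-4}\sum_{x\in\mathcal C}|\phi_x|\delta_{x/N}$. By (2.2) and Lemma 8,
$$p_N^{-1}\mathbb E\mathcal M_N(f)\to\int f\,\Gamma\quad(f\in C_c),\qquad\mathbb E|\mathcal M_N(f)-\mathcal I_N(f)|=o(p_N)\quad(f\in C_c^\infty).\tag{6.1}$$

**Proposition 13.** *For every $0\le f\in C_c(\mathbb R^d)$, $\;p_N^{-1}\mathbb E[1-e^{-\mathcal I_N(f)}]\to u_f(0)$.*

*Proof.* By (6.1) and uniform approximation, we may assume that $f$ is smooth, and we may replace $\mathcal I_N$ by $\mathcal M_N$.

By (2.9) and elliptic regularity, $u=u_f$ is smooth and solves $-\Delta u+u^2=f$. Equation (2.9) also gives $0\le u\lesssim\langle x\rangle^{2-d}$ and $|\nabla u|\lesssim\langle x\rangle^{1-d}$.

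Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to 1 on the unit ball and to 0 outside the ball of radius 2. For large $R$ put $H=\chi(\cdot/R)\,u$. Then
$$-\Delta H+H^2=f+\varrho_R,\qquad|\varrho_R|\lesssim R^{-d}\mathbf 1_{|x|\le2R}.$$
Apply Lemma 12 with $h=2s_NN^{-2}H_N$. It gives
$$p_N^{-1}\mathbb E[1-e^{-W}]\to u(0).$$

By Taylor's formula, $M_{\mathcal C}(\rho)=\mathcal M_N(-\Delta H)$ up to an error that is $o(p_N)$ in $L^1$. By Proposition 7, $\frac12\mathcal E_{\mathcal C}(h)=\mathcal M_N(H^2)$ up to an error of the same size. Thus, with constants independent of $R$,
$$\limsup_Np_N^{-1}\mathbb E|W-\mathcal M_N(f)|\lesssim R^{2-d},\qquad\limsup_Np_N^{-1}\mathbb EZ\le\int(u^2+|\varrho_R|)\,\Gamma\lesssim1.$$

Since $W\ge-Z$, splitting according to whether $Z\le K$ and using Lemma 12 gives
$$\mathbb E|e^{-W}-e^{-\mathcal M_N(f)}|\le e^K\,\mathbb E|W-\mathcal M_N(f)|+2\,\mathbb EZ/K.$$
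Divide by $p_N$, and let $N$, $R$ and $K$ tend to infinity in this order. ∎

## 7. Convergence of the range

Let $\pi_N(\varepsilon)$ be the $\mathbb P\otimes P_0$-probability that the $\psi^{\zeta_N}$-cluster of $0$ has fewer than $\varepsilon m_N$ vertices in $B_N$.

**Lemma 14.** $\lim_{\varepsilon\to0}\limsup_{N\to\infty}\pi_N(\varepsilon)=0$.

*Proof.* Fix a smooth $f$ with $\mathbf 1_{|x|\le1/2}\le f\le\mathbf 1_{|x|\le1}$. For $a\geq 0$ we have $a\mathbf 1_{a<\varepsilon}\le2\varepsilon(1-e^{-a/\varepsilon})$. So Proposition 13 and (2.10) give
$$\limsup_Np_N^{-1}\mathbb E[\mathcal I_N(f);\mathcal I_N(f)<\varepsilon]\le2\sqrt\varepsilon.$$
By (6.1), it follows that $\mathbb E[M_{\mathcal C}(f_N);\mathcal I_N(f)<\varepsilon]\lesssim\sqrt\varepsilon\,N^2$ for large $N$. By (2.2), $\mathbb E[\phi_0^2M_{\mathcal C}(f_N)]\lesssim N^2$. Cauchy–Schwarz now gives
$$\widehat{\mathbb E}[M_{\mathcal C}(f_N);\mathcal I_N(f)<\varepsilon]\lesssim\varepsilon^{1/4}N^2.$$

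Rewrite the left side using (3.1), and keep only times before $\zeta_N$. The field $\psi^t$ increases with $t$, so the left side is at least $\mathbb E\,E_0[L_N;\mathcal A]$. Here $\mathcal A$ is the event defining $\pi_N(\varepsilon)$, and $L_N=\sum_{y\in B_{N/2}}\ell_y(\zeta_N)$. Hence, for every $\eta>0$,
$$\pi_N(\varepsilon)\le P_0(L_N<\eta N^2)+C\varepsilon^{1/4}/\eta.$$
The variable $L_N$ is at least the exit time from $B_{N/2}$ of a continuous-time simple random walk. So $N^2/L_N$ is tight, and the lemma follows. ∎

Let $\Theta(N)=\widehat{\mathbb E}\,\mathbf 1\{\mathcal C\text{ contains a vertex outside }B_N\}$. Write $\mathbb B(z,\delta)$ for the open Euclidean ball.

**Lemma 15.** *(a) $\Theta(N)\lesssim p_N$. By (2.3), the same bound holds for the unweighted probability.*

*(b) For $z\in\mathbb R^d$ and $0<\delta<|z|/4$,*
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}p_N^{-1}\,\mathbb P\Big(\mathcal R_N\cap\mathbb B(z,\delta)\ne\emptyset,\ \mathcal I_N\big(\overline{\mathbb B}(z,5\delta)\big)<\varepsilon\Big)=0.$$

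*Proof.* (a) Apply Lemma 6 with $D$ the outer vertex boundary of $B_{3N}$ and $\tau=\zeta_N$. Take $F$ to be the indicator that the cluster of $0$ has fewer than $\varepsilon m_N$ vertices in $B_N$. Bounding the complementary event by Markov's inequality and (2.2), we get
$$\Theta(3N)\le\pi_N(\varepsilon)\Theta(N)+\frac{CN^2}{\varepsilon m_N}\le\pi_N(\varepsilon)\Theta(N)+\frac{C'p_N}\varepsilon.$$
Fix $\varepsilon$ such that $\pi_N(\varepsilon)\le1/20$ for large $N$. Since $p_N/p_{3N}\to9$, the ratio $\Theta(N)/p_N$ is bounded along powers of 3. Monotonicity of $\Theta$ gives (a).

(b) Call the event $\mathcal T$, and let $n=\lfloor\delta N\rfloor$. Let $D$ be the set of vertices within distance $\delta N+1$ of $Nz$, so that $\mathcal T\subset\{0\leftrightarrow D\}$.

Let $\tau'$ be the first time at which $X$ visits a vertex within distance $4\delta N$ of $Nz$. Let $\tau$ be the first later time at which it visits a vertex at distance more than $n$ from $X_{\tau'}$. For large $N$ we have $\tau\le\tau_D$ and $a_D(X_\tau)\le\Theta(n)$.

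The $\psi^\tau$-cluster of $0$ contains the cluster of $X_{\tau'}$ formed with the piece $X[\tau',\tau]$ alone. Also $X_{\tau'}+B_n\subset\overline{\mathbb B}(Nz,5\delta N)$. So Lemma 6 and the strong Markov property at $\tau'$ give
$$\widehat{\mathbb E}\mathbf 1_{\mathcal T}\le\Theta(n)\,\pi_n(\varepsilon m_N/m_n).$$
By (2.3) and (a), for every $\eta>0$,
$$\mathbb P(\mathcal T)\le\eta^{-1}\widehat{\mathbb E}\mathbf 1_{\mathcal T}+C\eta\,\mathbb P(0\leftrightarrow D)\lesssim p_n\big(\eta^{-1}\pi_n(\varepsilon m_N/m_n)+\eta\big).$$
Since $m_N/m_n\to\delta^{-4}$ and $p_n/p_N\to\delta^{-2}$, Lemma 14 proves (b). ∎

**Proof of Theorem 1.** By Lemma 15(a),
$$\limsup_Np_N^{-1}\mathbb P(\mathcal R_N\not\subset\mathbb B(0,R))\lesssim R^{-2}.\tag{7.1}$$
Together with (2.10), this extends Proposition 13 to all bounded continuous $f\ge0$.

Consider the finite measures
$$\mathbb Q_N=p_N^{-1}(1-e^{-\mathcal I_N(1)})\,\mathbb P,\qquad\mathbb Q=(1-e^{-\mathcal I(1)})\,\mathbb N.$$
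Applying the extended proposition to $f+1$ and to $f$ and subtracting, we get $\mathbb Q_N[e^{-\mathcal I_N(f)}]\to\mathbb Q[e^{-\mathcal I(f)}]$. By the continuity theorem for Laplace functionals [Ka, Chapter 4], the law of $\mathcal I_N$ under $\mathbb Q_N$ converges weakly to that of $\mathcal I$ under $\mathbb Q$.

By (7.1), the pairs $(\mathcal I_N,\mathcal R_N)$ are tight under $\mathbb Q_N$. Let $(\mathcal I,\mathcal R')$ be a subsequential limit. Then $\operatorname{supp}\mathcal I\subset\mathcal R'$, because this inclusion defines a closed set of pairs.

The condition in Lemma 15(b) defines an open set of pairs. So the portmanteau theorem shows that almost surely, for all rational $z,\delta$ with $0<\delta<|z|/4$,
$$\mathcal R'\cap\mathbb B(z,\delta)\neq\emptyset\quad\Longrightarrow\quad\mathcal I(\overline{\mathbb B}(z,5\delta))>0.$$
Hence $\mathcal R'\setminus\{0\}\subset\operatorname{supp}\mathcal I$. As $0\in\operatorname{supp}\mathcal I$, we conclude that $\mathcal R'=\operatorname{supp}\mathcal I$.

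This proves the theorem for every $F$ that vanishes when the total mass is below some $\eta>0$. For general $F$, cover the sphere of radius $\varepsilon$ by finitely many balls of radius $\varepsilon/5$ centred on it. Since $\mathcal R_N$ is connected, Lemma 15(b) gives
$$\lim_{\eta\to0}\limsup_Np_N^{-1}\mathbb P\big(\mathcal R_N\not\subset\mathbb B(0,\varepsilon),\ \mathcal I_N(1)<\eta\big)=0.$$
The corresponding statement under $\mathbb N$ holds by (2.10) and dominated convergence. Multiplying $F$ by a continuous cutoff in the total mass completes the proof. ∎

**Proof of Corollary 2.** By (2.10), neither $\mathcal I(1)$ nor $\inf\{r:\mathcal R\subset rD\}$ has atoms under $\mathbb N$. So Theorem 1 applies to the tail events of these two continuous functionals. This gives (i), and also
$$\mathbb P(|\mathcal C|\ge m_N)\sim\frac{p_N}{\sqrt\pi}=\Big(\frac{2\kappa^3s_N}{\pi m_N}\Big)^{1/2}.$$
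Since $m_{N+1}\sim m_N$ and $\log m_N\sim4\log N$, part (ii) follows.

Part (iii) follows from the continuous mapping theorem, the description of ISE in Section 2, and the identity $N\,\mathcal I_N(1)^{1/4}=(2s_N|\mathcal C|/\kappa)^{1/4}$.

For (iv), write
$$\mathbb E\sum_{\mathcal K}F(\mathcal I_N^{\mathcal K},\mathcal R_N^{\mathcal K})=\frac{N^dp_N}{m_N}\cdot\frac1{N^d}\sum_xp_N^{-1}\,\mathbb E\,\frac{F(\mathcal I_N^{\mathcal C_x},\mathcal R_N^{\mathcal C_x})}{\mathcal I_N^{\mathcal C_x}(1)}.$$
The summands are uniformly bounded and vanish outside $B_{CN}$. By Theorem 1 and translation invariance, they converge to $\mathbb N_z[F(\mathcal I,\mathcal R)/\mathcal I(1)]$ when $x/N\to z$. Since $N^dp_N/m_N=4s_N^2N^{d-6}$, bounded convergence proves (iv). ∎
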